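\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Sch}{\mathsf{P}}

\begin{document}

\title[Conformal invariants and essential groups]
{Scalar conformal invariants and essential conformal groups of Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lorentzian metrics whose scalar conformal invariants all vanish are classified in every dimension: on a dense open set they are conformal to Walker metrics with wave fronts of constant curvature. Every smooth closed Lorentzian four-manifold with essential conformal group is shown to belong to this class. In any dimension $n\geq4$, the Lorentzian Lichnerowicz conjecture is proved under a curvature condition at a single point. The metrics need not be analytic and the groups need not be connected.
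\end{abstract}

\maketitle

\section*{Introduction}

A \emph{scalar conformal invariant} is a linear combination $I(g)$ of complete contractions of the curvature tensor and its covariant derivatives such that $I(e^{2\lambda}g)=e^{w\lambda}I(g)$ for some $w<0$ and all functions $\lambda$. Examples are the squared norms of the Weyl tensor $W$ and, in dimension three, of the Cotton tensor. A Riemannian metric for which these invariants vanish is conformally flat. The essentially conformally symmetric metrics of Derdzinski and Roter \cite{DR} show that this fails in indefinite signature. So do their three-dimensional counterparts
\begin{equation}\label{eq:ecs}
2\,du\,dv+dx^2+(x^3+\mathfrak a(u)x)\,du^2,
\end{equation}
found by Calvi\~no-Louzao, Garc\'{\i}a-R\'{\i}o, Seoane-Bascoy and V\'azquez-Lorenzo \cite{CGSV}. The Lorentzian metrics whose scalar \emph{curvature} invariants vanish were determined in \cite{PPCM,CMPP}. The conformal condition is much weaker.

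The same degeneracy governs conformal symmetry. The group $\Conf(M,g)$ is \emph{essential} if it preserves no smooth metric conformal to $g$. This is the case for \eqref{eq:ecs} with $\mathfrak a=0$, although no metric \eqref{eq:ecs} occurs on a closed manifold \cite{Terek}. The \emph{Lorentzian Lichnerowicz conjecture}, which originates in \cite{DG}, asserts that a closed Lorentzian manifold of dimension $n\geq 3$ with essential conformal group is conformally flat. In every signature $(p,q)$ with $p,q\geq2$, Frances \cite{Frances} built counterexamples from a metric with parallel Weyl tensor. The Lorentzian conjecture has been proved for analytic metrics on simply connected manifolds \cite{MP}, and for the identity component in the analytic three-dimensional case \cite{FM}. It also holds for essential actions of simple Lie groups \cite{Pecastaing} and in the locally homogeneous setting \cite{Mehidi,LMZ}. A local version for analytic vector fields is proved in \cite{DFMPZ}.

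In what follows, manifolds are connected and metrics are $C^\infty$. The first result describes the conformal structures that scalar invariants cannot tell from the flat one.

\begin{theorem}\label{th:local}
All scalar conformal invariants of a Lorentzian manifold of dimension $n\geq3$ vanish if and only if, on a dense open set, it is locally conformal to a Walker metric
\begin{equation}\label{eq:wave}
2\,du\,dv+\big(-\varepsilon v^2+H_1(u,x)v+H_0(u,x)\big)du^2+2a_i(u,x)\,dx^i du+h_\varepsilon ,
\end{equation}
where $\varepsilon\in\{-1,0,1\}$, the functions $H_0,H_1,a_i$ are arbitrary, and $h_\varepsilon$ is a Riemannian metric of constant curvature $\varepsilon$ in the variables $x^1,\dots,x^{n-2}$ (with $h_\varepsilon=dx^2$ if $n=3$).
\end{theorem}

The family $\varepsilon=1$ is not accounted for by \cite{PPCM,CMPP}; see Remark \ref{re:eps}. The second result is global. By a \emph{null rotation} we mean a non-zero nilpotent element of $\mathfrak{so}(T_xM)$.

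\begin{theorem}\label{th:global}
Let $(M,g)$ be a closed Lorentzian manifold of dimension $n\geq4$. Suppose that there is a point at which some scalar conformal invariant is non-zero and the Weyl tensor is annihilated by no null rotation. Then $\Conf(M,g)$ preserves a smooth metric conformal to $g$.
\end{theorem}

The group need not be compact, as the product of a flat Lorentzian two-torus and a round sphere shows. In dimension four the condition on null rotations can be removed.

\begin{theorem}\label{th:four}
If a closed Lorentzian four-manifold has essential conformal group, then all its scalar conformal invariants vanish. Hence it is locally conformal to a metric \eqref{eq:wave} on a dense open set.
\end{theorem}

These results do not settle the conjecture. In dimension four they reduce it, for smooth metrics and the full conformal group, to the metrics \eqref{eq:wave}.

Several ideas are borrowed. The use of real invariant theory to align curvature tensors is due to Hervik \cite{Hervik}. Rescaling by a conformal invariant to obtain an invariant metric of finite volume is used in \cite{FT}. Lemma \ref{le:proper} follows Zimmer's methods \cite{Zimmer}, Lemma \ref{le:admissible} is a form of Hopf's argument, and Lemma \ref{le:exist} adapts Gromov's stratification \cite{Gromov}. The step that carries the information across the zero set of the invariants is the volume estimate of Lemma \ref{le:volume}.

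\section{Proof of Theorem \ref{th:local}}

We use the standard tractor formalism \cite{BEG,CS}. In a given metric, with Schouten tensor $\Sch$, a tractor is a triple $(\sigma,\mu,\rho)$ of squared norm $2\sigma\rho+|\mu|^2$. The canonical null tractor is $X=(0,0,1)$, and
\begin{equation}\label{eq:tractor}
\nabla(\sigma,\mu,\rho)=\big(d\sigma-\mu,\ \nabla\mu+\rho g+\sigma\Sch,\ d\rho-\Sch(\mu,\cdot)\big).
\end{equation}
The curvature $\Omega$ of this connection consists of the Weyl and Cotton tensors.

Fix a basis $e_0,e_-,e_1,\dots,e_{n-2},e_+,e_\infty$ of $\R^{2,n}$ whose non-zero products are $\langle e_0,e_\infty\rangle=\langle e_-,e_+\rangle=\langle e_i,e_i\rangle=1$. Let $\oo=\mathfrak{so}(2,n)$, and let $P\subset O(2,n)$, with Lie algebra $\pp$, be the stabilizer of the ray of $e_0$. The tractor frames sending this ray to that of $X$ form the Cartan bundle $\pi\colon B\to M$, with Cartan connection $\omega$. A frame $b$ determines a metric $g_b$ and a null frame on $T_{\pi(b)}M$. Weighted tractor fields are equivariant functions on $B$, and $\kappa$ denotes the function corresponding to $\Omega$. For $Z\in\oo$ put $\hat Z=\omega^{-1}(Z)$, and let $\exp(b,tZ)$ be its local flow. The fundamental derivative is given by $(\DD S)(Z)=\hat ZS$.

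Let $\beta\in\pp$ be the boost with $\beta e_\pm=\pm e_\pm$ that kills the other basis vectors. Its eigenvalues in a representation are the \emph{boost weights}; for instance $\oo=\oo_{-1}\oplus\oo_0\oplus\oo_1$. A vector is \emph{negative} if its components of boost weight $\geq0$ vanish. This notion depends only on the line $\R e_-$.

\begin{lemma}\label{le:null}
If all scalar conformal invariants vanish at $x$, then there is a frame $b$ over $x$ such that $\DD^j\kappa(b)$ is negative for $0\leq j\leq4$.
\end{lemma}

\begin{proof}
Since $X^\perp/X$ is a weighted cotangent bundle, wedging the two-form indices of $\Omega$ with $X$ gives a tractor tensor $K$ of conformal weight $-1$. As a function on $B$, it is the image of $\kappa$ under a fixed injective linear map commuting with $\beta$.

Put $S_j=(\DD^jK)^{\otimes n}$. It has conformal weight $-n$; let $k_j$ be its rank. The Thomas operator $D$ lowers the conformal weight by one and satisfies $X^AD_A=w(n+2w-2)$ on fields of weight $w$. Hence $S_j$ is a non-zero multiple of the contraction of $D^{k_j}S_j$ with $k_j$ copies of $X$.

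Consider the tuple $\tau=(X,D^{k_0}S_0,\dots,D^{k_4}S_4)$ at a frame over $x$. Any complete contraction of its entries is zero or a scalar conformal invariant. By Weyl's theorem, all homogeneous $O(2,n)$-invariant polynomials of positive degree therefore vanish at $\tau$. By the Hilbert--Mumford criterion over $\R$ \cite{Kempf}, there is a real diagonalizable $H\in\oo$ such that $\tau$ lies in the sum of the negative eigenspaces of $H$.

This sum does not change if $H$ is conjugated by the exponential of an element of negative $H$-weight. In $\R^{2,n}$ it is a null line or a null plane containing $X$, so after such a conjugation $X$ is an eigenvector. Changing the frame, we get
\[
H=\alpha H_0+\gamma\beta,\qquad \alpha>0,\quad\gamma\geq0,
\]
where $H_0e_0=-e_0$, $H_0e_\infty=e_\infty$, and $H_0$ kills the other basis vectors.

Contracting with $X$ shows that all $H$-weights of $S_j$ are smaller than $-k_j\alpha$. Its $H_0$-weights are at least $-k_j$, so its boost weights are negative. The same then holds for $\DD^jK$ and for $\DD^j\kappa$.
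\end{proof}

Let $N$ be a null tractor field that is orthogonal to $X$ and nowhere proportional to it. It projects to a null line field $\ell$ on $M$. We call $N$ \emph{adapted} if
\begin{itemize}
\item $\nabla_\xi N\in\R N$ for all $\xi\in\ell^\perp$, and
\item $\kappa(b)$ is negative whenever $be_-\in\R N$.
\end{itemize}

\begin{lemma}\label{le:adapted}
If all scalar conformal invariants vanish, then each point of a dense open set has a neighborhood that is conformally flat or carries an adapted tractor.
\end{lemma}

\begin{proof}
Let $T$ be the Weyl tensor if $n\geq4$ and the Cotton tensor if $n=3$, and work where $T\neq0$. By Lemma \ref{le:null}, $T_x$ is negative with respect to some null line $\ell(x)$. This line is unique, since a tensor that is negative for two lines has both negative and positive weights for the boost preserving them. Thus $\ell(x)$ is a semialgebraic function of $T_x$. On a dense open set it is smooth, and the highest boost weight $-m$ of $T$ is locally constant. Here $m\in\{1,2\}$.

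Fix such a point $x$ and a frame $b$ as in Lemma \ref{le:null}. Let $\xi\in\operatorname{span}(e_-,e_1,\dots,e_{n-2})$, and let $Z\in\oo$ be the translation with $Ze_0=\xi$. Put $b(t)=\exp(b,tZ)$ and $c=\pi\circ b$. Since $Z\in\oo_{-1}\oplus\oo_0$, the components of $T(b(t))$ of boost weight $\geq0$ are $O(t^5)$.

In the frame $b(t)$ write $\ell=\R\exp(E(t))e_-$, where $E(t)\in\mathfrak{so}(1,n-1)$ has boost weight $1$ and $E(0)=0$. Suppose that $E(t)=t^kE_0+O(t^{k+1})$ with $E_0\neq0$ and $k\leq2$. Then the weight zero component of $T(b(t))$ is
\[
\tfrac{1}{m!}\,t^{mk}E_0^m\,T_{-m}(b)+O(t^{mk+1}).
\]
As $E_0$ and $2\beta$ belong to an $\mathfrak{sl}_2$-triple, $E_0^m$ is injective in boost weight $-m$. Since $mk\leq4$, this is a contradiction. Hence $E(t)=O(t^3)$.

Choose near $x$ a smooth lift $N\perp X$ of $\ell$. For $\eta\in\ell^\perp$, the class of $\nabla_\eta N$ modulo $N$ and $X$ is a vector $s(\eta)\in\ell^\perp/\ell$. Replacing $N$ by $N+\rho X$ adds $\rho\eta$ to $s(\eta)$. We may therefore assume that $s$ is trace-free on a fixed complement of $\ell$ in $\ell^\perp$. In the frame $b(t)$ we have, after rescaling $N$ along $c$,
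\begin{equation}\label{eq:N}
N=e_-+\rho(t)e_0+O(t^3),\qquad \nabla_{\dot c}N=\dot\rho(t)e_0+\rho(t)\xi+O(t^2).
\end{equation}
At $t=0$ this gives $s(\xi)=\rho(0)\xi$ for every $\xi$. So $\rho(0)=0$, which means that $be_-\in\R N$, and $s=0$ at $x$.

The same argument gives $s=0$ at all nearby points. Since $\dot c(t)$ lies in $\ell^\perp$ up to $O(t^3)$, Equation \eqref{eq:N} now gives $\rho(t)=O(t^2)$ when $\xi$ is spacelike. Thus $\nabla_\xi N\in\R N$ at $x$ for the spacelike vectors $\xi\in\ell^\perp$, and these span $\ell^\perp$.
\end{proof}

\begin{lemma}\label{le:walker}
A metric that carries an adapted tractor is locally conformal to a metric \eqref{eq:wave} on a dense open set.
\end{lemma}

\begin{proof}
Put $F=\ell^\perp$. Negativity of $\kappa$ gives
\begin{equation}\label{eq:neg}
\Omega(F,F)N=0,\quad \Omega(\ell,\cdot)N=0,\quad \Omega(F,\cdot)N\subset\R N,\quad W(F,F,F,F)=0.
\end{equation}
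Write $\nabla N=a\otimes N+\theta\otimes S$ with $\ker\theta=F$. Then $\langle S,N\rangle=0$ and $\langle S,X\rangle\neq0$. The first identity in \eqref{eq:neg} says that $d\theta$ and $da$ vanish on $F$. Hence locally $F=\ker du$, and after rescaling $N$ and redefining $S$,
\begin{equation}\label{eq:NS}
\nabla N=du\otimes S.
\end{equation}
Now $\Omega N=-du\wedge\nabla S$, so \eqref{eq:neg} yields
\begin{equation}\label{eq:S}
\nabla_\ell S=0,\qquad \nabla_FS\subset\R N.
\end{equation}
In particular $\langle S,S\rangle$ is a function of $u$. Near each point of a dense open set we can reparametrize $u$ so that $\langle S,S\rangle=-\varepsilon\in\{-1,0,1\}$ and $\langle S,X\rangle<0$.

Use the metric of the conformal class in which $S=(-1,s,q)$, and write $N=(0,\mu,\rho)$. The first slots of \eqref{eq:NS} and \eqref{eq:S} give $\mu=du$ and $s=c\,du$ for some function $c$. Hence $q=\varepsilon/2$. The second slot of \eqref{eq:NS} reads $\nabla du+\rho g=c\,du^2$. Evaluating it on the null vector $V=\operatorname{grad}u$ gives $\rho=0$. The third slot then gives $\Sch(V,\cdot)=-q\,du$. For $\xi\in F$, the second slot of $\nabla_\xi S$ is $\xi(c)du+q\,g(\xi,\cdot)-\Sch(\xi,\cdot)$. Together with \eqref{eq:S}, we obtain
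\[
\nabla du=c\,du^2,\qquad V(c)=-\varepsilon,\qquad \Sch=\tfrac{\varepsilon}{2}g\ \text{ on }F\times F .
\]

Take coordinates $(u,v,x)$ with $V=\partial_v$. Then $g=2\,du\,dv+\Phi\,du^2+2a_i\,dx^idu+h$ and $\partial_vg=2c\,du^2$. So $a_i$ and $h$ do not depend on $v$, and $\Phi_{vv}=-2\varepsilon$.

The level sets of $u$ are totally geodesic, and the curvature of $g$ restricted to $F$ is that of $h$ at fixed $u$. By the last identity in \eqref{eq:neg}, $h$ has constant curvature $\varepsilon$ when $n\geq4$. A $u$-dependent change of the coordinates $x$ makes $h=h_\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local}]
Necessity follows from Lemmas \ref{le:adapted} and \ref{le:walker}. Conversely, let $p=(u_0,v_0,x_0)$ be a point of \eqref{eq:wave}. The maps
\[
(u,v,x)\mapsto\big(u_0+t(u-u_0),\,v_0+t^{-1}(v-v_0),\,x\big)
\]
fix $p$. As $t\to0$, the pulled-back metrics converge smoothly to
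\[
2\,du\,dv-\varepsilon(v-v_0)^2du^2+h_\varepsilon .
\]
This is a product of spaces of constant curvatures $-\varepsilon$ and $\varepsilon$, so it is conformally flat. Hence every scalar conformal invariant vanishes at $p$, and by density it vanishes everywhere.
\end{proof}

\begin{remark}\label{re:eps}\rm
Let $n\geq4$. Where $W\neq0$, the number $\varepsilon$ is a conformal invariant. Indeed, $W$ determines $\ell=\R\partial_v$, and $N=(0,du,0)$ spans the only lift of $\ell$ that is parallel along $\ell^\perp$. It satisfies \eqref{eq:NS} with $\langle S,S\rangle=-\varepsilon$.

If all scalar curvature invariants of a metric vanish, then $\ell$ is parallel along $\ell^\perp$ and $\Sch(\ell,\cdot)=0$ by \cite{CMPP}. Then $S$ is proportional to some $(-1,s,0)$ with $s\perp\ell$, so $\varepsilon\leq0$. Thus the metrics \eqref{eq:wave} with $\varepsilon=1$ and $W\neq0$ are not conformal to any such metric. Examples arise from $H_1=a_i=0$ and any $H_0$ whose Hessian on the sphere is not pure trace. In dimension four, waves of this kind on the Bertotti--Robinson universe appear in \cite{PO}.
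\end{remark}

\section{Proof of Theorem \ref{th:global}}

Let $G=\Conf(M,g)$. If $G$ is compact, the conclusion follows by averaging, so we assume that it is not. The group $G$ acts properly on $B$ and preserves $\omega$. Consequently,
\begin{equation}\label{eq:star}
\text{$G$ preserves no non-zero finite measure on $B$.}
\end{equation}
On the other hand, an invariant $I$ of weight $w$ defines a $G$-invariant metric $\hat g=|I|^{-2/w}g$ on $\{I\neq0\}$, and this metric has finite volume.

Put $a_t=\exp(t\beta)$ and $A=\{a_t\}$. Measures on $B/A$ are lifted to $B$ by means of $dt$. Subsets of $B$ and functions on them are called \emph{invariant} if they are $G\times A$-invariant.

\begin{lemma}\label{le:proper}
{\rm(i)} Fix a finite $G$-invariant measure on $B/A$. Let $r\colon B\to[0,\infty]$ be measurable and $G$-invariant, with $r(ba_t)=e^{ct}r(b)$ for some $c\neq0$. Then $r\in\{0,\infty\}$ almost everywhere. A measurable $G$-invariant and $A$-equivariant map into a tensor representation, or into a Grassmannian of $\oo$, takes $A$-fixed values almost everywhere.

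{\rm(ii)} Let $T$ be a finite family of $G$-invariant tensor fields on a $G$-invariant open subset of $\{I\neq0\}$. Then the stabilizer of $T_x$ in $O(T_xM)$ is non-compact for almost every $x$.
\end{lemma}

\begin{proof}
(i) The sets $\{1/k\leq r\leq k\}$ are $G$-invariant and have finite measure, so they are null by \eqref{eq:star}. For the second claim, apply this to the norms of the weight components or, for a Grassmannian, to their ratios in Pl\"ucker coordinates.

(ii) Orbits of algebraic actions admit a Borel cross-section \cite{Zimmer}. Over the set where the stabilizer is compact, consider the $\hat g$-orthonormal frames in which $T$ lies in this cross-section. Over each point they form one orbit of a compact group. Its Haar measure and the volume of $\hat g$ define a finite $G$-invariant measure on $B$, which must be zero.
\end{proof}

Let $P_\beta=\{p\in P:\Ad_p\beta=\pm\beta\}$. Then
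\[
P_\beta=\big(\R_+\times O(1,1)\times O(n-2)\big)\ltimes\R^{n-2},
\]
and its Lie algebra is $\pp\cap\oo_0$. Call a smooth $G$-invariant $P_\beta$-subbundle $\cB\subset B$ over an open subset of $M$ \emph{admissible} if $\cB/A$ carries a finite $G$-invariant measure in the Lebesgue class.

\begin{lemma}\label{le:admissible}
Let $\cB$ be admissible, and let $\psi$ be a locally bounded, measurable, invariant function on $\cB$.

{\rm(i)} $\omega(T_b\cB)=L_-(b)\oplus\oo_0\oplus L_+(b)$, where $L_\pm(b)\subset\oo_{\pm1}$ are lines not contained in $\pp$.

{\rm(ii)} The distributional derivative of $\psi$ along $\omega^{-1}(L_\pm)$ vanishes.

{\rm(iii)} Let $Q\subset\cB$ be open and relatively compact, and let $\chi_\delta$ be a mollifier on $\oo_0$. For small $\delta$, the function
\[
\psi_\delta(b)=\int_{\oo_0}\psi(\exp(b,Z))\chi_\delta(Z)\,dZ
\]
is smooth and invariant on $GQA$.
\end{lemma}

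\begin{proof}
(i) By Lemma \ref{le:proper} and continuity, $\omega(T_b\cB)$ is $A$-fixed, and hence graded. It meets $\pp$ in $\pp\cap\oo_0$ and projects onto $\oo/\pp$. This gives (i).

(ii) Let $V_\pm$ be the section of $\omega^{-1}(L_\pm)$ whose class in $\oo/\pp$ is a fixed generator of weight $\pm1$. These vector fields are $G$-invariant, and $a_t$ rescales them by $e^{\mp t}$. Applying Lemma \ref{le:proper} to the exit times shows that their flows $\phi_s$ are complete almost everywhere. For $\epsilon>0$ put
\[
r(b)=\sup\Big\{r:\ \int_0^s|\psi(\phi_{s'}b)-\psi(b)|\,ds'\leq\epsilon s\ \text{ for all }s\leq r\Big\}.
\]
By Lebesgue's differentiation theorem $r>0$ almost everywhere. By Lemma \ref{le:proper} it follows that $r=\infty$ almost everywhere. Now let $\epsilon\to0$.

(iii) The function $\psi_\delta$ is invariant because $A$ centralizes $\oo_0$. Since $\kappa$ is $A$-fixed on $\cB$, the distribution $\omega^{-1}(\oo_0)$ is integrable there. Thus $\psi_\delta$ is obtained from $\psi$ by a smooth kernel along the leaves, and all its leafwise derivatives are locally bounded. Moreover $V_\pm\psi_\delta=0$ by (ii). So, for a basis $Z_i$ of $\oo_0$ and every $k$, the elliptic operator $V_+^{2k}+V_-^{2k}+\sum\hat Z_i^{2k}$ sends $\psi_\delta$ to a locally bounded function. Hence $\psi_\delta$ is smooth.
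\end{proof}

We shall spread the ergodic components of such a bundle over all of $M$. A \emph{model} is a pair $(\Sigma,\eta)$ with the following properties.
\begin{itemize}
\item[(a)] $\eta\in\Lambda^d\oo$ is a non-zero decomposable vector. The subspace it defines is $\hh=L_-\oplus\hh_0\oplus L_+$, where $L_\pm\subset\oo_{\pm1}$ are lines and $\beta\in\hh_0\subset\oo_0$.
\item[(b)] $\Sigma\subset B$ is an invariant, injectively immersed submanifold, possibly disconnected, with $\omega(T_b\Sigma)=\hh$ for all $b\in\Sigma$.
\item[(c)] For the density on $\Sigma$ that gives $\eta$ unit volume, $\Sigma/A$ has total volume one, and $G$ acts ergodically on it.
\end{itemize}
A model is \emph{saturated} if $\Sigma$ is preserved by the local flows in $B$ of all $\hat Z$ with $Z\in\hh$.

\begin{lemma}\label{le:exist}
Under the hypotheses of Theorem \ref{th:global}, a model exists.
\end{lemma}

\begin{proof}
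Let $U$ be the non-empty, open, $G$-invariant set where $I\neq0$ and no null rotation annihilates $W$. An algebraic subgroup of $O(1,n-1)$ without unipotent elements is reductive, and its semisimple part is compact. Its Lie algebra therefore contains at most one pair $\pm\beta_x$ of conjugates of $\beta$, and exactly one if the group is non-compact. By Lemma \ref{le:proper}(ii), the stabilizer of $W_x$ contains such a pair for almost every $x\in U$.

A normalized divergent sequence of conjugates of $\beta$ accumulates at a null rotation. So $\beta_x$ is locally bounded, and the pair $\pm\beta_x$ exists and is continuous on all of $U$. It is also smooth. Indeed, let $E_\pm\in\mathfrak{so}(1,n-1)$ have weight $\pm1$ and let $W'$ be a Weyl tensor of weight zero. The map $(E_-,E_+,W')\mapsto e^{E_-}e^{E_+}W'$ is an immersion at $(0,0,W_x)$, and a continuous lift of a smooth map through an immersion is smooth.

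Use $\hat g$ to view $\beta_x$ as an adjoint tractor, and let $\cB$ consist of the frames in which it equals $\pm\beta$. Then $\cB/A$ is the product of a compact principal bundle over $U$ with $\R_+\times\R^{n-2}$, and $G$ acts trivially on the second factor. As $\hat g$ has finite volume, $\cB$ is admissible.

Among the smooth invariant submersions $F$ from non-empty invariant open subsets of $\cB$ to $\R^k$, choose one with $k$ maximal. Restrict it to $GQA$, where $Q$ is a relatively compact box in which the fibers of $F$ are connected. By maximality, every smooth invariant function on $GQA$ is a function of $F$. By Lemma \ref{le:admissible}(iii), the same holds almost everywhere for bounded measurable invariant functions. So the fibers of $F$ give the ergodic decomposition \cite{Varadarajan}. For almost every fiber $\Sigma$, the quotient $\Sigma/A$ carries a finite ergodic invariant measure in its Lebesgue class.

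The subspace $\hh=\omega(\ker dF)$ is $A$-fixed by Lemma \ref{le:proper}. It is thus a smooth invariant function, and so it is constant on $\Sigma$. It contains $\beta$, and it contains $L_\pm$ by Lemma \ref{le:admissible}(ii). A constant density on $\hh$ defines an invariant measure on $\Sigma/A$. By ergodicity this is a multiple of the finite one, and we normalize $\eta$ accordingly.
\end{proof}

Fix the dimension $d$ of this model. In the trivialization $\omega$, the linearized flow of $\hat Z$ is
\begin{equation}\label{eq:transport}
\dot Y=-[Z,Y]+\kappa(Z,Y).
\end{equation}
Since $\kappa(Z,\cdot)=0$ for $Z\in\pp$, this is the parallel transport of a linear connection on the adjoint tractor bundle $\cA=B\times_P\oo$ over $M$, known as Killing transport. We write $b\beta\in\cA$ and $b\eta\in\Lambda^d\cA$ for the elements represented by $\beta$ and $\eta$ in the frame $b$.

Let $\cM$ be the set of pairs $(b,\eta)$ such that $b\in\Sigma$ for some saturated model $(\Sigma,\eta)$. It is preserved by $G$ and by $P_\beta$.

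\begin{lemma}\label{le:moves}
Every model is contained in a saturated one. The set $\cM$ is preserved by transport \eqref{eq:transport} along the flow lines of $\hat Z$, both for $Z\in\hh$ and for $Z\in\oo_0$. In the first case $\eta$ does not change.
\end{lemma}

\begin{proof}
Let $(\Sigma,\eta)$ be a model. By Lemma \ref{le:proper} and ergodicity, $\kappa$ is $A$-fixed and constant on $\Sigma$. For $Z\in L_\pm$, the flow of $\hat Z$ on $\Sigma$ is complete almost everywhere, again by Lemma \ref{le:proper}. For $Z\in\hh_0$, the exit time from $\Sigma$ is invariant and hence constant almost everywhere. It decreases along the flow, so it is infinite.

Thus the closure of $\Sigma$ in $B$ is preserved by the local flows of these three kinds of fields. On this closure $\kappa$ is constant, so \eqref{eq:transport} preserves $\hh$ for $Z\in\hh$. By the orbit theorem \cite{Sussmann}, the orbits of these flows in the closure are integral manifolds of $\omega^{-1}(\hh)$. Let $\Sigma^+$ be the union of the orbits that meet $\Sigma$. It is preserved by the local flows of all $\hat Z$ with $Z\in\hh$.

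The set $\Sigma$ is open in $\Sigma^+$. By the completeness just proved, its indicator function has zero derivative along vector fields spanning $T\Sigma^+$. Hence $\Sigma^+\setminus\Sigma$ is null, and $(\Sigma^+,\eta)$ is a saturated model.

For $Z\in\hh$, transport multiplies $\eta$ by $e^{ct}$ for a constant $c$. If $Z\in L_\pm$, then $c=0$ by the grading. If $Z\in\hh_0$, then $c=0$ because the flow descends to $\Sigma/A$, which has finite volume.

Finally, let $Z\in\oo_0$, and suppose that its time-$t$ flow $\phi_t$ is defined at some $b\in\Sigma$. The domain of $\phi_t$ meets $\Sigma$ in a non-empty invariant open set $\Sigma_0$, which is conull. The transported vector $\eta_t$ is $G$-invariant and $A$-equivariant on $\Sigma_0$, so it is $A$-fixed and constant. The dimensions of the graded parts of its subspace do not change, by continuity in $t$. Hence $(\phi_t\Sigma_0,\eta_t)$ is a model, and its saturation contains $\phi_tb$.
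\end{proof}

Fix positive definite norms on $\oo$ and on the bundle $\cA$, and hence on their exterior powers.

\begin{lemma}\label{le:volume}
There is a constant $C$ such that $|b\beta|\leq C|b\eta|$ for all $(b,\eta)\in\cM$.
\end{lemma}

\begin{proof}
Fix a compact subset of $B$ that projects onto $M$. Write $b=b_0p$ with $b_0$ in this subset and $p\in P$. Put $\beta'=\Ad_p\beta$ and $\eta'=\Ad_p\eta$. Their norms are uniformly comparable to $|b\beta|$ and $|b\eta|$.

Let $\Sigma$ be the saturated model through $b$. For a uniform $\delta>0$, the set
\[
\mathcal D=\{\exp(b_0,Z):Z\in\Ad_p\hh,\ |Z|<\delta\}
\]
is an embedded disc lying in a fixed compact subset of $B$. Its volume in the Riemannian metric defined by $\omega$ has a uniform positive lower bound. By saturation $\mathcal Dp\subset\Sigma$, and the volume of $\mathcal Dp$ in $\Sigma$ is at least $c/|\eta'|$.

If both $b'$ and $b'a_t$ lie in $\mathcal Dp$, then $pa_tp^{-1}=e^{t\beta'}$ lies in a fixed compact subset of $P$. Since $e^{t\beta'}-e^{-t\beta'}=2\sinh(t)\beta'$, we get $|t|\leq C'/|\beta'|$. So every $A$-orbit meets $\mathcal Dp$ in a set of length at most $2C'/|\beta'|$. As $\Sigma/A$ has volume one, $c/|\eta'|\leq2C'/|\beta'|$.
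\end{proof}

\begin{lemma}\label{le:extend}
There is an admissible bundle over all of $M$.
\end{lemma}

\begin{proof}
The conjugates of $\beta$ stay away from zero. By Lemma \ref{le:volume}, $\eta\neq0$ on the closure $\overline\cM\subset B\times\Lambda^d\oo$. Property (a), the invariance under transport, and Lemma \ref{le:volume} all pass to $\overline\cM$.

\emph{Local sections.} Let $(b,\eta)\in\overline\cM$. Suppose that a generator $Z$ of $L_+$ or $L_-$ lies in $\pp$. Its flow line $b\exp(sZ)$ stays in one fiber, so $b\eta$ is constant along it. But $\Ad_{\exp sZ}\beta=\beta\mp sZ$ is unbounded, which contradicts Lemma \ref{le:volume}.

Hence $\hh+\oo_0$ projects onto $\oo/\pp$. Flowing successively along $L_+$, along $L_-$, and along a complement of $\pp\cap\oo_0$ in $\oo_0$ gives a smooth local section of $\overline\cM\to M$ through $(b,\eta)$. For this section, the covariant derivative of $b\eta$ for the connection \eqref{eq:transport} vanishes at $\pi(b)$.

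\emph{Surjectivity.} Let $r(x)\in(0,\infty]$ be the infimum of $|b\eta|$ over the fiber of $\overline\cM$ at $x$. The orbit $\Ad_P\beta$ is closed, as it is defined by $Ye_0=0$, $Y^3=Y$ and $\operatorname{tr}Y^2=2$. By Lemma \ref{le:volume}, for each $R$ the pairs $(b\beta,b\eta)$ with $(b,\eta)\in\overline\cM$ and $|b\eta|\leq R$ therefore form a compact set. So $r$ is lower semicontinuous, and the infimum is attained wherever it is finite.

At such a point, the local sections show that the upper right derivative of $r$ along any curve of unit speed is at most $C_1r$. Here speed refers to an auxiliary Riemannian metric, and $C_1$ depends only on the connection \eqref{eq:transport} and the chosen norms over the compact manifold $M$. Thus, along a curve starting where $r$ is finite, the inequality $r(t)\leq r(0)e^{(C_1+1)t}$ persists slightly beyond any time at which it holds. It also passes to limits, so it holds for all $t\geq0$. By Lemmas \ref{le:exist} and \ref{le:moves}, $r$ is finite somewhere. Hence it is finite everywhere.

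\emph{Uniqueness.} We claim that the pair $\pm b\beta$ depends only on $\pi(b)$. First note that two commuting $P$-conjugates of $\beta$ agree up to sign. Indeed, their linear parts do, and the remaining difference is both nilpotent and semisimple. Suppose then that $(b_1,\eta_1)$ and $(b_2,\eta_2)$ in $\overline\cM$ lie over $x$, and that $b_1\beta$ and $b_2\beta$ do not commute.

Approximate these pairs by points of saturated models $\Sigma_1$ and $\Sigma_2$. Push the volume of $\Sigma_i/A$ forward by $\exp(\cdot,Z)$, which is defined almost everywhere, and average over $Z$ in a small ball of $\oo_0$. This gives finite $G$-invariant measures $m_1,m_2$ on $B/A$. By the construction of the local sections, if the approximation is close enough, the part of $m_i$ near $b_iA$ projects to a measure with positive density on a neighborhood of $x$.

Let $m_{i,y}$ be the conditional probability measures of $m_i$ on the fibers over $M$, and let $\mu=\min(\pi_*m_1,\pi_*m_2)$. The measure $\int m_{1,y}\otimes m_{2,y}\,d\mu(y)$ is finite and $G$-invariant. It gives positive mass to the pairs $(bA,b'A)$ with $[b\beta,b'\beta]\neq0$.

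For such a pair, $b'\beta$ has a non-zero component of weight $1$ or $-1$ in the frame $b$. For one of the two signs, this happens on a set of positive mass. Requiring that component to have norm one selects a unique frame in $bA$, and this selection is $G$-equivariant. It produces a non-zero finite $G$-invariant measure on $B$, contrary to \eqref{eq:star}.

It follows that the projection $\cB$ of $\overline\cM$ to $B$ is a $G$-invariant $P_\beta$-subbundle over $M$. It is smooth because of the local sections. The measures $m_i$ above are carried by $\cB/A$, and $\dim(\hh+\oo_0)=\dim\cB$. So each point of $\cB/A$ has a neighborhood on which such a measure has positive density. A countable weighted sum of their absolutely continuous parts shows that $\cB$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:global}]
Let $\cB$ be given by Lemma \ref{le:extend}. It defines a smooth $G$-invariant splitting of $TM$ into an unordered pair of null lines and a spacelike distribution $\mathcal C$.

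Write $L_\pm=\R\,e_\pm\wedge z_\pm$, where $z_\pm$ is orthogonal to $e_+$ and $e_-$ and $\langle z_\pm,e_0\rangle=1$. The vectors $e_0$ and $z_++z_-$ span a Lorentzian plane. These planes define a smooth $G$-invariant plane subbundle of the tractor bundle containing $X$, that is, a $G$-invariant Weyl connection. Hence there is a one-form $\nu$ on $M$ such that, writing $f^*g=e^{2\lambda_f}g$, we have $d\lambda_f=f^*\nu-\nu$ for all $f\in G$. In particular,
\begin{equation}\label{eq:harnack}
|d\lambda_f(\xi)|\leq C(1+e^{\lambda_f})|\xi|\qquad\text{for }\xi\in\mathcal C.
\end{equation}

Put $\sigma=\inf_{f\in G}e^{\lambda_f}\leq1$. The measurable tensor $\sigma^2g$ is $G$-invariant. Since $I\circ f=e^{w\lambda_f}I$, we have $\sigma>0$ on $\{I\neq0\}$. By \eqref{eq:harnack}, the functions $\min(\lambda_f,0)$ are uniformly Lipschitz along $\mathcal C$. So the derivatives of $\sigma$ along $\mathcal C$ are bounded by a multiple of $\sigma$.

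The ratio of $\sigma^2g$ to $g_b$ is an invariant function on $\cB$. By Lemma \ref{le:admissible}(ii), the same bound holds along the two null lines. Thus $\sigma$ agrees almost everywhere with a Lipschitz function satisfying $|d\sigma|\leq C'\sigma$. This function is not identically zero, so it has a positive lower bound. Therefore the continuous functions $\lambda_f$ are uniformly bounded below and, passing to inverses, also above.

Since $G$ preserves a Weyl connection, it follows that $GQ$ is relatively compact in $\cB/A$ whenever $Q$ is. Choose such an open set $Q$ projecting onto $M$, and let $\psi$ be the indicator function of $GQ$. Apply Lemma \ref{le:admissible}(iii) on a neighborhood of the closure of $GQ$. For small $\delta$, the function $\psi_\delta$ is smooth, $G$-invariant, non-negative and compactly supported on $\cB/A$. It is positive somewhere on every fiber.

The fibers of $\cB/A$ carry canonical measures $db$ induced by a left Haar measure of $P_\beta/A$. Then
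\[
\tilde g_x=\int_{\cB_x/A}\psi_\delta(b)\,g_b\,db
\]
is a smooth $G$-invariant metric conformal to $g$.
\end{proof}

\section{Proof of Theorem \ref{th:four}}

Only one fact specific to dimension four is needed. Under $\mathfrak{so}(1,2)\subset\mathfrak{so}(1,3)$, the Weyl tensors decompose into representations of spin $2$, and the Cotton tensors into representations of spins $1$ and $2$. So a non-zero Weyl tensor annihilated by a null rotation has pure boost weight $-2$, that is, Petrov type N. Also, no non-zero Cotton tensor is fixed by $\mathfrak{so}(1,2)$.

\begin{proof}[Proof of Theorem \ref{th:four}]
Suppose that $G$ is essential, and hence non-compact, and that some invariant $I$ is not identically zero. Invariants vanish on conformally flat open sets, so $U=\{I\neq0,\ W\neq0\}$ is non-empty. By Theorem \ref{th:global}, $W$ has type N on $U$.

Work with the metric $\hat g$. Its Bel--Robinson tensor is $\theta^{\otimes4}$ for a smooth null one-form $\theta$, which is defined and $G$-invariant up to sign. Put $\ell=\R\theta^\sharp$. Apply Lemma \ref{le:proper}(ii) to the family consisting of $W$, the Cotton tensor, $\Sch$, and the tensor squares of $\theta$ and $\nabla^2\theta$. No boost annihilates $W$. So at almost every point there is a null rotation $E$ that annihilates all these tensors.

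The null rotation $E$ fixes $\ell$, so it has boost weight $-1$. It therefore kills each weight component separately. By $\mathfrak{sl}_2$-theory, the components of positive weight vanish and those of weight zero are fixed by $\mathfrak{so}(1,2)$. Hence the Cotton tensor is negative, and for $\xi\in\ell^\perp$,
\[
\Sch(\xi,\theta^\sharp)=0,\qquad |\nabla_\xi\theta|^2=-(\nabla^2_{\xi,\xi}\theta)(\theta^\sharp)=0.
\]
By continuity these conclusions hold on all of $U$. Since $\nabla_\xi\theta$ is orthogonal to $\theta$, it is proportional to $\theta$.

By \eqref{eq:tractor}, the tractor $N=(0,\theta,0)$ is adapted. Lemma \ref{le:walker} and Theorem \ref{th:local} now give $I=0$ on $U$, a contradiction. So all scalar conformal invariants vanish, and Theorem \ref{th:local} gives the local form.
\end{proof}

\begin{remark}\rm
The conjecture thus holds for every closed Lorentzian four-manifold that has one point of Petrov type I, II or D. It also holds for every Lorentzian metric on a closed oriented four-manifold of non-zero signature, because the squared norm of the Pontryagin form is a scalar conformal invariant.
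\end{remark}

\end{document}
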